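\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\sB}{\mathsf B}
\newcommand{\sR}{\mathsf R}
\newcommand{\sW}{\mathsf W}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{Two-sided sparse Hanson-Wright inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to absolute constants, every moment of order $r\ge2$ of a quadratic form in independent centered random variables. The formula is deterministic and needs no tail or regularity assumption. In particular, it gives the optimal Hanson-Wright inequality for a subgaussian vector multiplied entrywise by Bernoulli selectors, for every matrix and all selection probabilities. One consequence is that the operator norm in Zhou's inequality can be replaced by a probability-weighted norm in which only $r$ coordinates keep full weight. For symmetric variables and matrices with zero diagonal we also prove matching upper and lower tail bounds at every level. The proof reduces all distributions to sparse random signs, and shows that the large deviations of these are governed by marginals of pairs.
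\end{abstract}

{\bf Keywords:} Hanson-Wright inequality; Sparse quadratic forms; Two-sided moment estimates; Relative entropy.

AMS Subject Classification: 60E15.

\section{Introduction}

This paper is about the true size of the deviations of a sparse quadratic form. Let $X\in\R^m$ have independent centered components with subgaussian norms $\|X_i\|_{\psi_2}\le K$. Let $\xi_1,\dots,\xi_m$ be independent Bernoulli variables with means $p_i\in(0,1]$, independent of $X$, and let $X\circ\xi$ be the entrywise product. For $Q=(X\circ\xi)^TA(X\circ\xi)$, Zhou \cite[Theorem 1.1]{Zhou} proved a tail bound whose moment form is
\begin{equation}\label{zhou}
\|Q-\E Q\|_r\le CK^2\big(\sqrt{r\bar M}+r\|A\|_2\big),\qquad
\bar M=\sum_i p_ia_{ii}^2+\sum_{i\ne j}p_ip_ja_{ij}^2 .
\end{equation}
Here $r\ge2$, and we write $\|\cdot\|_r$ for the $L_r$ norm of a random variable and $\|A\|_2$ for the operator norm. The second term does not see the sparsity. Later bounds do see it, but they are better than \eqref{zhou} for some matrices and worse for others. Our aim is a formula for $\|Q-\E Q\|_r$ that is correct in both directions.

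We first treat {\em sparse signs}. A sparse sign with parameter $p$ equals $1$ or $-1$ with probability $p/2$ each, and equals $0$ otherwise. Every other distribution will be reduced to this case. Since $Q$ depends only on $A+A^T$, all matrices $A$ below are symmetric, with rows $a_1,\dots,a_m$.

The following definitions depend on $r\ge2$ and $p=(p_i)$. Let $\phi(s,b)=s\log(1+s/b)$ for $s\ge0$ and $b>0$, with $\phi(0,0)=0$. Set
\begin{align*}
\cK_r&=\Big\{x\in\R^m:\ |x_i|\le 1\wedge e^rp_i\ \text{ for all } i,\ \ \sum_i\phi(|x_i|,p_i)\le r\Big\},\\
N_r(v)&=N_r(v,p)=\sup_{x\in\cK_r}\ip{v,x}+\Big(\sum_ip_i|v_i|^r\Big)^{1/r}.
\end{align*}
Call a symmetric matrix $w$ with nonnegative entries {\em admissible} if there is a vector $\rho$ with
\begin{equation}\label{rho}
p_i\le\rho_i\le\sqrt{p_i}\wedge e^rp_i,\qquad \sum_i\rho_i\log(\rho_i/p_i)\le r,
\end{equation}
for which $s_{ij}=w_{ij}/\rho_i$ and $h_i=\sum_j\phi(s_{ij},\rho_j)$ satisfy, for all $i,j$,
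\begin{align*}
&\text{(W1)}\quad s_{ij}\le1\wedge e^r\rho_j, &&\text{(W2)}\quad \textstyle\sum_k\rho_kh_k\le r,\\
&\text{(W3)}\quad h_i\le\log(e/\rho_i), &&\text{(W4)}\quad \textstyle\sum_k\phi(s_{ik},p_k)\le r .
\end{align*}
One may think of $\rho$ as raised selection probabilities and of $w$ as covariances. Then (W2) bounds the total mutual information, (W3) limits what one coordinate can carry, and (W4) says that the change seen by one row is not too unlikely. Define a bilinear term, a row term and a pair term by
\[
\sB_r=\sup_{x,y\in\cK_r}x^TAy,\qquad
\sR_r=\Big(\sum_ip_iN_r(a_i)^r\Big)^{1/r},\qquad
\sW_r=\sup_{w\text{ admissible}}\sum_{i,j}|a_{ij}|w_{ij},
\]
and put $\Gamma_r(A,p)=\sB_r+\sR_r+\sW_r$. We also allow a countable index set with $\sum p_i<\infty$, in which case these quantities are suprema over finite sets of indices. The letters $c,C$ denote positive absolute constants, and $\asymp$ means equality up to such constants.

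\begin{theorem}\label{T1}
Let $Z$ be a vector of independent sparse signs with parameters $p_i$, and let $Z'$ be an independent copy. For every symmetric $A$ and every $r\ge2$,
\[
\|Z^TAZ'\|_r\asymp\Gamma_r(A,p).
\]
\end{theorem}

To pass to other distributions, we give each dyadic scale of each coordinate its own index. For a random vector $X$ let
\[
p^X_{(i,k)}=\PP(2^k\le|X_i|<2^{k+1}),\quad k\in\mathbb Z,\qquad
A^\sharp_{(i,k),(j,l)}=2^{k+l}a_{ij}\one_{\{i\ne j\}} .
\]
Indices of probability zero are discarded. Sparsifying $X$ simply multiplies $p^X_{(i,k)}$ by $p_i$.

\begin{theorem}\label{T2}
Let $X_1,\dots,X_m$ be any independent centered random variables of finite variance, and let $V_i=X_i^2-\E X_i^2$. For every symmetric $A$ and every $r\ge2$,
\[
\|X^TAX-\E X^TAX\|_r\asymp\Gamma_r(A^\sharp,p^X)+N_r\big((2^ka_{ii})_{(i,k)},p^V\big).
\]
\end{theorem}

Moments of sparse variables can be dominated by very rare events, so a sharp tail bound needs a truncation. Fix $t>0$ and $r\ge2$, and take $p=p^X$. Let $\bar B$, with rows $\bar b_u$, be the matrix $A^\sharp$ with its entries clipped to $[-t,t]$. Let $H=\{u:N_r(\bar b_u)>t\}$, and obtain $B'$ from $\bar B$ by setting the rows and columns in $H$ to zero. For a small absolute constant $c_0$ define
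\[
G_r(t)=\Gamma_r(B',p)+t\Big(\sum_{u\in H}p_u\Big)^{1/r},\qquad
\Lambda(t)=\sup\big(\{2\}\cup\{r\ge2:G_r(t)\le c_0t\}\big).
\]

\begin{theorem}\label{T3}
Let $X_1,\dots,X_m$ be any independent symmetric random variables, and let $A$ be symmetric with zero diagonal. For every $t>0$,
\[
\PP(|X^TAX|>Ct)\le Ce^{-\Lambda(t)}\qquad\text{and}\qquad \PP(|X^TAX|>t/C)\ge e^{-C\Lambda(t)} .
\]
\end{theorem}

We now collect the tools. The function $\phi$ is jointly convex and homogeneous of degree one, hence subadditive. It increases in $s$ and decreases in $b$, the ratio $\phi(s,b)/s^2$ decreases in $s$, and
\begin{equation}\label{phi}
\frac{s^2}{s+b}\le\phi(s,b)\le\frac{s^2}{b},\qquad \phi(\theta s,b)\le\theta\phi(s,b)\quad(0\le\theta\le1).
\end{equation}
We write $\KL$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information.

\begin{lemma}\label{Lent}
{\rm(a)} If $\pi,\nu$ are laws on a finite set and $g$ takes values in $\{-1,0,1\}$, then
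$\phi(|\E_\pi g-\E_\nu g|,\nu(g\ne0))\le2\KL(\pi\|\nu)$.

{\rm(b)} If $\nu$ is the law of a sparse sign with parameter $b$, and $0\le s\le1$, then
$\KL((1-s)\nu+s\delta_1\|\nu)\le4\phi(s,b)$.
\end{lemma}

\begin{lemma}\label{Llin}
{\rm(a)} For any seminorm $\|\cdot\|$ on $\R^m$, any $\lambda\ge1$ and any $x\in\cK_{\lambda r}$,
\[
\|x\|\le\lambda\sup_{y\in\cK_r}\|y\|+\lambda e^\lambda\Big(\sum_ip_i\|e_i\|^r\Big)^{1/r}.
\]
{\rm(b)} For $Z$ as in Theorem~\ref{T1}, $\|\ip{v,Z}\|_r\asymp N_r(v)$.
\end{lemma}

Part (b) is a dual form of Lata{\l}a's estimate for sums \cite{L97}. Besides the symmetrization, Khintchine and Paley-Zygmund inequalities, we use three published results.

{\bf Hoffmann-J{\o}rgensen's inequality} \cite[Proposition 6.8]{LT}. If $U_i$ are independent symmetric vectors in a normed space and $U=\sum U_i$, then there is $t_0\ge0$ with
\begin{equation}\label{HJ}
\PP(\|U\|\ge t_0)\ge e^{-3r},\qquad (\E\|U\|^r)^{1/r}\le Ct_0+C\Big(\sum_i\E\|U_i\|^r\Big)^{1/r}.
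\end{equation}

{\bf Decoupling} \cite{PM}. Let $A$ be symmetric with zero diagonal, let $X$ have independent components, and let $X'$ be an independent copy. Then $\PP(|X^TAX|>Ct)\le C\PP(|X^TAX'|>t)$ for all $t>0$, and the same holds with the two forms exchanged.

{\bf Tail comparison} \cite[Section 3.2]{KW}. Let $(U_i)$ and $(V_i)$ be sequences of independent symmetric variables with $\PP(|U_i|>Lt)\le L\PP(|V_i|>t)$ for all $i$ and $t>0$. Then $\PP(|\ip{v,U}|>C_Lt)\le C_L\PP(|\ip{v,V}|>t)$ for all $v$ and $t>0$.

Integrating the last two statements gives the corresponding comparisons of $L_r$ norms.

Section~\ref{S2} discusses earlier work and specializes the results to subgaussian vectors. Theorems~\ref{T1}, \ref{T2} and \ref{T3} are proved in Sections~\ref{S3}, \ref{S4} and \ref{S5}. The appendices contain the proofs of the two lemmas above and of Corollary~\ref{C2}.

\section{Consequences and related work}\label{S2}

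For $p_i\equiv1$, the bound \eqref{zhou} is the Hanson-Wright inequality in the form of \cite{RV}. Write $D_x=\mathrm{diag}(x)$. In the setting of \eqref{zhou}, Dai, He, Wang and Zhu \cite[Theorem 2]{DHWZ25} obtained the alternative bound
\begin{equation}\label{four}
CK^2\Big(\sqrt{r\bar M}+r\|D_p^{1/2}AD_p^{1/2}\|_2+r^{3/2}\max_i\Big(\sum_ja_{ij}^2p_j\Big)^{1/2}+r^2\max_{i,j}|a_{ij}|\Big).
\end{equation}
For bounded variables this type of estimate goes back to \cite{GLZ}, and \cite{DW} extends it to polynomials. Logarithmic improvements of the largest-entry term appear in \cite{HWZ,DHWZ26}.

Two-sided formulas with constants independent of $r$ are known for log-concave tails \cite{L99,AL} and for log-convex tails \cite{KL}. Meller \cite{M19,M26} obtained them under the condition $\|X_i\|_{2q}\le\alpha\|X_i\|_q$ for all $q\ge1$, with constants depending on $\alpha$. A sparse sign has $\alpha\ge p^{-1/2}$, so these constants degenerate for sparse variables. General distributions were treated in \cite{PK}, with constants depending on $r$.

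He, Wang and Zhu \cite[Section 2]{HWZ} asked for an inequality for Bernoulli vectors that is optimal at all sparsities, and for a subgaussian bound that unifies theirs with \eqref{zhou}. Lower bounds for the moments were asked for in \cite[Section 1]{DHWZ25}. Theorem~\ref{T2} answers these questions. For the subgaussian class it takes the following form.

\begin{corollary}\label{C1}
Let $p^*_{(i,k)}=p_ie^{-4^k}$ for integers $k\ge0$. In the setting of \eqref{zhou},
\[
\|Q-\E Q\|_r\le CK^2\Big(\Gamma_r(A^\sharp,p^*)+N_r\big((4^ka_{ii})_{(i,k)},p^*\big)\Big).
\]
If $X$ is standard Gaussian, the reverse inequality holds up to an absolute constant, for all $A$, $p$ and $r\ge2$.
\end{corollary}

\begin{proof}
Take $K=1$, and let $Z_{ik}$ be independent sparse signs with parameters $p^*_{(i,k)}$. By \eqref{tails} below, the tail of $|\sum_k2^kZ_{ik}|$ lies between $cp_ie^{-Ct^2}$ and $Cp_ie^{-ct^2}$. The tail of $|\xi_iX_i|$ obeys the upper bound, and obeys both bounds in the Gaussian case. The same holds, with $t$ in place of $t^2$, for $\sum_k4^kZ_{ik}$ and $\xi_iX_i^2$, and in the Gaussian case also for $\xi_i(X_i^2-1)$.

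The argument of Section~\ref{S4} now applies with $p^*$ in place of the dyadic profiles. For the diagonal sum $Q_d$, bound $\|Q_d\|_r$ from above by symmetrizing $\sum a_{ii}\xi_iX_i^2$. In the Gaussian case, bound it from below by $\frac12\|Q_d-\E(Q_d|\xi)\|_r=\frac12\|\sum a_{ii}\xi_i(X_i^2-1)\|_r$.
\end{proof}

The quantity $\Gamma_r$ is variational, and we make no claim that it can be computed efficiently. It does yield a closed-form improvement of \eqref{zhou}. Let $p\vee\one_I$ be the vector $p$ with the coordinates in $I$ raised to one, and put
\[
\tau_r(A)=\max_{|I|\le r}\big\|D_{p\vee\one_I}^{1/2}\,A\,D_{p\vee\one_I}^{1/2}\big\|_2 .
\]

\begin{corollary}\label{C2}
In the setting of \eqref{zhou}, for every $r\ge2$,
\[
\|Q-\E Q\|_r\le CK^2\big(\sqrt{r\bar M}+r\tau_r(A)\big).
\]
In particular, $|Q-\E Q|$ is at most $e$ times this bound with probability at least $1-e^{-r}$.
\end{corollary}

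Clearly $\tau_r(A)\le\|A\|_2$. Splitting the matrix into blocks along $I$ shows that $r\tau_r(A)$ is also at most twice the sum of the last three terms in \eqref{four}. So Corollary~\ref{C2} contains both \eqref{zhou} and \eqref{four}, and it can be much smaller than either. For an integer $r$, take $p_i=1/r$, and let $A$ be the direct sum of the $r^2\times r^2$ matrix with all entries $r^{-2}$ and the matrix $r^{-1}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Corollary~\ref{C2} gives $CK^2$, while both earlier bounds are of order at least $K^2r$.

\begin{remark}
The pair term cannot be omitted. Let $A$ be a symmetric Hadamard matrix, let $p_i=1/m$, and let $m\to\infty$ with $r$ fixed. Then $\sB_r\le e^{2r}/\sqrt m\to0$ and $\sR_r\asymp k$, where $k=r/\log r$. For large $m$ the choice $\rho_i=k/m$, $w_{ij}=k\sqrt r/m^2$ is admissible, so $\sW_r\ge k\sqrt r$.
\end{remark}

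Several ideas in the proofs are borrowed. Conditioning on a random set of coordinates to reduce pairwise mutual information is the pinning, or correlation rounding, method of \cite{Mo,RT}. It was applied to mean-field approximation in \cite{JKR}. The separate treatment of a few heavy rows is modelled on \cite{L99}, and the passage between moments and quantiles is in the spirit of \cite{HM}.

\section{Proof of Theorem~\ref{T1}}\label{S3}

Assume first that the index set is finite and $A\neq0$. Write $S=Z^TAZ'$, let $P$ be the law of $(Z,Z')$, and drop the subscript $r$ from $\sB,\sR,\sW,\Gamma$. For $x\in\cK_r$ we have $|\ip{a_j,x}|\le N_r(a_j)$, and so $N_r(Ax)\le\sB+\sR$. Two applications of Lemma~\ref{Llin}(a) give
\begin{equation}\label{bil}
N_r(Ax)\le C_\lambda(\sB+\sR),\qquad y^TAx\le C_\lambda(\sB+\sR)\qquad(x,y\in\cK_{\lambda r}).
\end{equation}

Let $\pi$ be a law of $(Z,Z')$ with $\pi\le e^{\lambda r}P$. Relative entropy with respect to a product measure is superadditive, so
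\begin{equation}\label{info}
\begin{gathered}
\sum_i\KL(\pi_{Z_i}\|P_{Z_i})+\sum_j\KL(\pi_{Z'_j}\|P_{Z'_j})\le\lambda r,\\
\sum_jI(Z;Z'_j)\le\lambda r,\qquad\sum_iI(Z_i;Z')\le\lambda r .
\end{gathered}
\end{equation}
For the second bound, note that $I(Z;Z_j')\le\E_\pi\KL(\pi_{Z'_j|Z}\|P_{Z'_j})$, and that these terms sum to at most $\E_\pi\KL(\pi_{Z'|Z}\|P_{Z'})\le\KL(\pi\|P)$. The third bound is symmetric.

{\bf Part I: Upper bound.} We use two lemmas, proved in Sections~\ref{S31} and \ref{S32}.

\begin{lemma}\label{Lq}
Either $\|S\|_r\le C\sR$, or $\PP(S\ge c_1\|S\|_r)\ge e^{-7r}$, where $c_1>0$ is absolute.
\end{lemma}

\begin{lemma}\label{Lpair}
Let $\lambda\ge1$ and $\pi\le e^{\lambda r}P$, and put $J(\pi)=\sum_{i,j}I(Z_i;Z_j')$. Then
$\E_\pi S\le C_\lambda(1+J(\pi)/r)\,\Gamma$.
\end{lemma}

We may assume the second alternative of Lemma~\ref{Lq}. Let $\pi$ be $P$ conditioned on that event. Then $\pi\le e^{7r}P$ and $\E_\pi S\ge c_1\|S\|_r$. The sum $J(\pi)$ may be large, and we reduce it by conditioning.

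For $T\subset[m]$ let $\Phi(T)=\sum_jI(Z_T;Z_j')$, computed under $\pi$. By \eqref{info}, $0\le\Phi\le7r$. Let $T$ contain each index independently with probability $s$. The chain rule gives
\[
\frac{d}{ds}\E\Phi(T)=\frac1{1-s}\E\sum_{i\notin T}\big(\Phi(T\cup\{i\})-\Phi(T)\big)
=\frac1{1-s}\E\sum_{i\notin T}\sum_jI(Z_i;Z'_j\,|\,Z_T).
\]
By the mean value theorem we can fix $s\in(0,1/2)$ at which this is at most $14r$.

Let $\pi^{T,z}$ be obtained by conditioning $\pi$ on $Z_T=z$ and then replacing $Z_T$ by an independent sample from $P$. Put $S_T=\sum_{i\notin T}Z_i(AZ')_i$, and let $f_T$ be the density of $\pi_{Z_T}$ with respect to $P_{Z_T}$. Then
\[
\pi^{T,z}\le\frac{e^{7r}}{f_T(z)}P,\qquad \E_{\pi^{T,z}}S=\E_\pi(S_T\,|\,Z_T=z),\qquad \E_T\E_\pi J(\pi^{T,Z_T})\le14r .
\]
On the event $\{f_T(Z_T)\ge e^{-\lambda r}\}$ we apply Lemma~\ref{Lpair} with $\lambda+7$. The complementary event has $\pi$-probability at most $e^{-\lambda r}$. Under $P$, the sum $S_T$ is a conditional expectation of $S$, so $\|S_T\|_{L_r(\pi)}\le e^7\|S\|_r$. By H\"older's inequality the complementary event contributes at most $e^{7-\lambda(r-1)}\|S\|_r$. Therefore
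\[
\tfrac12c_1\|S\|_r\le(1-s)\E_\pi S=\E_T\E_\pi S_T\le15\,C_{\lambda+7}\Gamma+e^{7-\lambda}\|S\|_r .
\]
Choosing $\lambda$ with $e^{7-\lambda}\le c_1/4$ gives $\|S\|_r\le C\Gamma$.

{\bf Part II: Lower bound.} Applying Lemma~\ref{Llin}(b) in each of the two vectors gives $\sB\le C\|S\|_r$. Averaging over the signs of $Z$ gives $\E|S|^r\ge\sum_ip_i\E|\ip{a_i,Z'}|^r$, so $\sR\le C\|S\|_r$.

It remains to bound $\sW$. Fix an admissible $w$ with its vector $\rho$. Let $Y$ be a vector of independent sparse signs with parameters $\rho_j$, and call its law $\nu$. Put
\[
F=AY,\qquad \ell_j=\log(\rho_j/p_j),\qquad L=\sum_j\ell_j|Y_j|,\qquad G=\{L\le144r\}.
\]
Then $\E_\nu L\le r$ and $d\nu/dP_{Z'}\le e^L$. The next lemma is proved in Section~\ref{S33}.

\begin{lemma}\label{Ltest}
For each $i$ there is a function $x_i=x_i(Y)$ with $0\le x_i\le1\wedge e^{2r}p_i$ such that
\[
\E_\nu\phi(x_i,p_i)\le C\rho_i(h_i+\ell_i),\qquad \E_\nu\big(\one_Gx_i|F_i|\big)\ge c\sum_j|a_{ij}|w_{ij}.
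\]
\end{lemma}

Let $\Delta=r^{-1}\sum_i\phi(x_i,p_i)$ and $N=N_r(F)$. By (W2) and \eqref{rho}, $\E_\nu\Delta\le C$. By \eqref{phi} we have $x/(1+\Delta)\in\cK_{2r}$. Also $\sum x_i^2/p_i\le(1+e^{2r})r\Delta$, so $e^{-2r}x/(1+\sqrt\Delta)\in\cK_r$. Hence
\[
\sum_ix_i|F_i|\le\min\big\{CN(1+\Delta),\ e^{2r}N(1+\sqrt\Delta)\big\}.
\]
Let $\Theta=e^{148}\|N_r(AZ')\|_r$, which is at most $C\|S\|_r$ by Lemma~\ref{Llin}(b). Use the first bound on $\{N\le\Theta\}$, and the second with the Cauchy-Schwarz inequality on $\{N>\Theta\}$. Since $N^2\le\Theta^{2-r}N^r$ on the latter event,
\[
\E_\nu\Big(\one_G\sum_ix_i|F_i|\Big)\le C\Theta+Ce^{2r}\big(e^{144r}\Theta^{2-r}\,\E N_r(AZ')^r\big)^{1/2}\le C\Theta .
\]
Lemma~\ref{Ltest} now gives $\sW\le C\|S\|_r$.

Finally, suppose the index set is countable and $\sum p_i<\infty$. Then $S$ is almost surely a finite sum. Its $L_r$ norm is the supremum of the norms of its restrictions to finite index sets, by Fatou's lemma and by averaging over signs. So the theorem extends to this case, and so does Lemma~\ref{Llin}(b). \qed

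\subsection{Proof of Lemma~\ref{Lq}}\label{S31}

Put $\|v\|_*=\|\ip{v,Z}\|_r\asymp N_r(v)$, so that $\|S\|_r^r=\E\|AZ'\|_*^r$. By \eqref{HJ} there is $t_0$ with $\PP(\|AZ'\|_*\ge t_0)\ge e^{-3r}$ and $\|S\|_r\le C(t_0+\sR)$. Suppose that $\|S\|_r\ge C_0\sR$ with $C_0$ large. Then $t_0\ge c\|S\|_r$.

The variable $U=(\sum_ip_i|(AZ')_i|^r)^{1/r}$ satisfies $\|U\|_r\le C\sR$. Fix a small absolute $\varepsilon>0$. If $C_0$ is large enough, Markov's inequality gives $\PP(U>\varepsilon t_0)\le e^{-3r}/2$. For each value of $Z'$ with $\|AZ'\|_*\ge t_0$ and $U\le\varepsilon t_0$, applying \eqref{HJ} in $Z$ gives $\PP(|S|\ge ct_0\,|\,Z')\ge e^{-3r}$. Since $S$ is symmetric, $\PP(S\ge ct_0)\ge e^{-6r}/4\ge e^{-7r}$. \qed

\subsection{Proof of Lemma~\ref{Lpair}}\label{S32}

All covariances and mutual informations in this proof are taken under $\pi$.

{\bf Step 1. Choosing $\rho$.} Let
\[
\gamma_i=\max\{\pi(Z_i\ne0),\pi(Z_i'\ne0),p_i\},\qquad\delta=\frac1{4\lambda},\qquad\rho_i=p_i\vee\delta\gamma_i .
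\]
Lemma~\ref{Lent}(a) and \eqref{info} give $\sum\phi(\gamma_i-p_i,p_i)\le2\lambda r$. If $\rho_i>p_i$, then $\gamma_i>4p_i$, so $\rho_i\log(\rho_i/p_i)\le2\delta\phi(\gamma_i-p_i,p_i)$. Hence $\sum\rho_i\log(\rho_i/p_i)\le r$. Put
\[
J_i=I(Z_i;Z')+I(Z_i';Z)+\sum_j\big(I(Z_i;Z_j')+I(Z_j;Z_i')\big),\qquad\kappa=2\lambda+2J(\pi)/r .
\]
By \eqref{info}, $\sum J_i\le\kappa r$. Let $H$ be the set of indices $i$ for which
\[
\rho_i>\sqrt{p_i}\wedge e^rp_i\qquad\text{or}\qquad J_i>\kappa\rho_i\big(r\wedge\log(e/\rho_i)\big).
\]
Give the index $i$ the cost $\omega_i=r\wedge\log(e/p_i)$, so that $1\le\omega_i\le r$. In the first case $\omega_i\le4\log(\rho_i/p_i)$; here we use that $\rho_i>\sqrt{p_i}$ forces $\rho_i=\delta\gamma_i\le1/4$ and thus $p_i\le1/16$. In the second case $\rho_i\omega_i\le J_i/\kappa+\rho_i\log(\rho_i/p_i)$. Therefore
\begin{equation}\label{cheap}
\sum_{i\in H}\rho_i\omega_i\le5r .
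\end{equation}

{\bf Step 2. Removing the indices in $H$.} Let $U\subset[m]$ and $F=AD_{\one_U}Z'$. We claim that
\begin{equation}\label{exc}
\E_\pi\Big|\sum_{i\in H}Z_iF_i\Big|\le C_\lambda(\sB+\sR).
\end{equation}
Call a nonzero vector $z$ with entries in $\{-1,0,1\}$ a {\em block} if its support lies in $H$ and has total cost at most $r$. Let $E_z$ be the event that $Z$ agrees with $z$ on that support. Split $Z_H$ greedily into $n$ blocks with disjoint supports. Any two consecutive blocks have total cost above $r$, so $n\le1+2r^{-1}\sum_H\omega_i|Z_i|$. By \eqref{cheap}, $\E_\pi n\le1+10/\delta$. For any $\Theta>0$,
\[
\Big|\sum_{i\in H}Z_iF_i\Big|\le n\Theta+\Theta^{1-r}\sum_{z\text{ block}}\one_{E_z}|\ip{z,F}|^r .
\]
We bound the $\pi$-expectation of the last sum by $e^{\lambda r}$ times its $P$-expectation. Under $P$, the event $E_z$ is independent of $F$.

The blocks with a single index contribute at most $\sum p_i\E|F_i|^r\le(C\sR)^r$. In any other block all costs are below $r$, so $\omega_i=\log(e/p_i)\ge\phi(1,p_i)$ and $e^rp_i\ge1$ on its support. Such a block lies in $\cK_r$, and \eqref{bil} gives $\|\ip{z,F}\|_r\le CN_r(Az)\le C(\sB+\sR)$. Moreover $\sum_zP(E_z)\le\prod_{i\in H}(1+p_i)\le e^{5r}$ by \eqref{cheap}. Taking $\Theta$ to be a large multiple of $e^\lambda(\sB+\sR)$ proves \eqref{exc}.

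The same estimate holds with $Z$ and $Z'$ exchanged. Thus the terms of $S$ with $i\in H$ or $j\in H$ contribute at most $C_\lambda(\sB+\sR)$ to $\E_\pi S$.

{\bf Step 3. Means and covariances.} The restrictions of $\E_\pi Z$ and $\E_\pi Z'$ to $H^c$ belong to $\cK_{2\lambda r}$, by Lemma~\ref{Lent}(a) and \eqref{info}. So \eqref{bil} bounds the contribution of the products of means. Let
\[
u_{ij}=\tfrac12\big(|\Cov(Z_i,Z_j')|+|\Cov(Z_j,Z_i')|\big)\,\one_{\{i,j\notin H\}} .
\]
It remains to bound $\sum|a_{ij}|u_{ij}$. Put $\varepsilon=\delta^2/(2\kappa)$. We have $u_{ij}\le2\gamma_i$ and $u_{ij}\le2e^{2\lambda r}p_ip_j$, and hence
\begin{equation}\label{u1}
\varepsilon u_{ij}\le\rho_i,\qquad\varepsilon u_{ij}\le e^{2\lambda r}p_ip_j .
\end{equation}
Apply Lemma~\ref{Lent}(a) to $g=Z_iZ_j'$, comparing the joint law with the product of its marginals. By convexity, $\phi(u_{ij},\gamma_i\gamma_j)\le I(Z_i;Z_j')+I(Z_j;Z_i')$. Since $\rho_i\rho_j\ge\delta^2\gamma_i\gamma_j$, it follows that
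\begin{equation}\label{u2}
\sum_j\phi(\varepsilon u_{ij},\rho_i\rho_j)\le J_i/\kappa .
\end{equation}

Next fix $i\notin H$. For $\sigma=\pm1$ let $\theta_\sigma=\delta\pi(Z_i=\sigma)/(2\rho_i)$, and let $\pi^\sigma$ be the law of $Z'$ given $Z_i=\sigma$. Then $2\sum_\sigma\theta_\sigma\le1$ and
\[
\frac{\delta|\Cov(Z_i,Z_j')|}{2\rho_i}\le\sum_\sigma\theta_\sigma\big(|\E_{\pi^\sigma}Z_j'|+|\E_\pi Z_j'|\big).
\]
Because $\pi_{Z'}\le e^{\lambda r}P_{Z'}$, we have $\KL(\pi^\sigma\|P_{Z'})\le\lambda r+\KL(\pi^\sigma\|\pi_{Z'})$. Convexity, Lemma~\ref{Lent}(a) and superadditivity give
\[
\sum_j\phi\Big(\frac{\delta|\Cov(Z_i,Z_j')|}{2\rho_i},p_j\Big)
\le\sum_\sigma\theta_\sigma\big(4\lambda r+2\KL(\pi^\sigma\|\pi_{Z'})\big)
\le2\lambda r+\frac{I(Z_i;Z')}{\rho_i}\le2\kappa r .
\]
The last step uses $i\notin H$. The same bound holds for $\Cov(Z_j,Z_i')$. Averaging the two and scaling by $\delta/\kappa$, we obtain
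\begin{equation}\label{u3}
\sum_j\phi(\varepsilon u_{ij}/\rho_i,p_j)\le r .
\end{equation}

{\bf Step 4. Conclusion.} Let $w_{ij}=\varepsilon u_{ij}$ when this is at most $e^r\rho_i\rho_j$, and let $w_{ij}=0$ otherwise. Reset $\rho_i=p_i$ for $i\in H$, where $w$ vanishes. Then \eqref{rho} holds. Condition (W1) follows from \eqref{u1}, conditions (W2) and (W3) from \eqref{u2} and the definition of $H$, and (W4) from \eqref{u3}. So $w$ is admissible.

Each discarded entry has $\phi(\varepsilon u_{ij},\rho_i\rho_j)\ge r\varepsilon u_{ij}$, so by \eqref{u2} the discarded entries sum to at most one. By H\"older's inequality and \eqref{u1}, they contribute at most $e^{2\lambda}(\sum p_ip_j|a_{ij}|^r)^{1/r}\le e^{2\lambda}\sR$ to $\sum|a_{ij}|\varepsilon u_{ij}$. Hence $\sum|a_{ij}|u_{ij}\le\varepsilon^{-1}(\sW+e^{2\lambda}\sR)\le C_\lambda\kappa\Gamma$. \qed

\subsection{Proof of Lemma~\ref{Ltest}}\label{S33}

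Fix $i$, and write $b_j=|a_{ij}|$, $s_j=s_{ij}$, $t_j=s_j/\rho_j$, $h=h_i$ and $\ell=\ell_i$. Let $g=\sum b_js_j$, which we may assume positive. The required lower bound is $c\rho_ig$. Changing signs of the $Y_j$ preserves $\nu$ and $G$, so we may assume $F_i=\sum b_jY_j$.

Put $\bar t=\rho_i^{-1}\wedge e^r\ge1$. By (W1) and the symmetry of $w$, we have $t_j\le\bar t$. By (W3) and (W4), $h\le\log(e\bar t)\le\bar t$. It suffices to construct $x_i$ with $0\le x_i\le\rho_i\bar t$.

{\bf Step 1. A square function.} For $U\subset[m]$ let $q=(\sum_{j\in U}t_j^2|Y_j|)^{1/2}$ and $x_i=\rho_i(q\wedge\bar t)$. Since $t/\log(1+t)$ is increasing and $h=\sum\rho_jt_j\log(1+t_j)$,
\[
\E_\nu q^2\le h\bar t/\log(1+\bar t)\le2\bar t^{\,2}.
\]
Given $|Y_j|=1$, the $j$th term adds at most $\bar t^{\,2}$ to $q^2$ and at most $r$ to $L$. Markov's inequality for the other terms shows that the event $E=\{q\le3\bar t,\ L\le5r\}$ has conditional probability at least $1/2$. On $E$ we have $x_i\ge\rho_iq/3$, and $E$ does not depend on the signs. The Khintchine and Cauchy-Schwarz inequalities give
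\begin{equation}\label{gain}
\E_\nu(\one_Gx_i|F_i|)\ge c\rho_i\E_\nu\Big(\one_E\sum_{j\in U}b_jt_j|Y_j|\Big)\ge c\rho_i\sum_{j\in U}b_js_j .
\end{equation}
Since $\phi(s,p_i)/s^2$ is decreasing, $\phi(x_i,p_i)\le\sum_{j\in U}|Y_j|\phi(\rho_it_j,p_i)$. Thus
\begin{equation}\label{cost}
\E_\nu\phi(x_i,p_i)\le\rho_i\sum_{j\in U}s_j\log(1+e^\ell t_j)\le\rho_i\min\Big\{e^\ell h,\ h+\ell\sum_{j\in U}s_j\Big\}.
\end{equation}

If $\ell\le1$, take $U=[m]$, and the lemma follows. If $\ell>1$, let $\delta=1/192$ and $U=\{j:b_j>\delta g\}$, so that $\sum_Us_j\le1/\delta$. Then \eqref{gain} and \eqref{cost} prove the lemma provided $\sum_Ub_js_j\ge g/2$.

{\bf Step 2. Planting.} In the remaining case, $\ell>1$ and $\sum_{j\notin U}b_js_j>g/2$. Let $\zeta_j$, $j\notin U$, be independent Bernoulli variables with means $\delta s_j$. Sample $Y$ from $\nu$, overwrite $Y_j$ by $1$ whenever $\zeta_j=1$, and call the resulting law $\nu'$. By Lemma~\ref{Lent}(b), $\KL(\nu'\|\nu)\le4\delta h$.

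The sum $\sum b_j\zeta_j$ has mean $\mu\ge\delta g/2$ and variance at most $\delta g\mu\le2\mu^2$. By the Paley-Zygmund inequality it is at least $\mu/2$ with probability at least $1/12$. Given $\zeta$, the rest of $F_i$ is symmetric. So $\nu'(F_i\ge\delta g/4)\ge1/24$.

Considering the cases $s_j\le\rho_j$ and $s_j>\rho_j$, we see that $s_j\ell_j\le\rho_j\ell_j+\phi(s_j,p_j)$. By (W4), $\E_{\nu'}L\le3r$, and so $\nu'(G^c)\le1/48$. The event $E=G\cap\{F_i\ge\delta g/4\}$ therefore has $\nu'(E)\ge1/48$. The inequality $\nu'(E)\log(1/\nu(E))\le\KL(\nu'\|\nu)+\log2$ gives $\nu(E)\ge2^{-48}e^{-h}$.

Set $x_i=c_2\rho_i\one_E/\nu(E)$ with $c_2=2^{-48}/e$. Then $x_i\le\rho_ie^{h-1}\le\rho_i\bar t$, and
\[
\E_\nu(\one_Gx_i|F_i|)\ge\frac{c_2\delta}4\rho_ig,\qquad
\E_\nu\phi(x_i,p_i)\le c_2\rho_i\log(1+e^{\ell+h})\le2c_2\rho_i(\ell+h).
\]
This proves the lemma. \qed

\section{Proof of Theorem~\ref{T2}}\label{S4}

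Write $X^TAX-\E X^TAX=Q_d+Q_o$, with diagonal sum $Q_d=\sum a_{ii}V_i$ and off-diagonal sum $Q_o$. Replace each $X_i$ by an independent copy with probability $1/2$, and take the conditional expectation given $X$. This turns $Q_d+Q_o$ into $Q_d/2+Q_o/4$ and does not increase the $L_r$ norm. Since $Q_d=4(Q_d/2+Q_o/4)-(Q_d+Q_o)$, we conclude that
\[
\|Q_d+Q_o\|_r\asymp\|Q_d\|_r+\|Q_o\|_r .
\]

Let $Z_{ik}$ be independent sparse signs whose parameters satisfy $\sum_kp_{ik}\le1$. Put $\tilde X_i=\sum_k2^kZ_{ik}$ and $T_i(t)=\sum_{k:2^k>t}p_{ik}$. Then
\begin{equation}\label{tails}
\PP(|\tilde X_i|>2t)\le T_i(t)\le4\PP(|\tilde X_i|>t).
\end{equation}
Indeed, let $k$ be the largest index with $Z_{ik}\ne0$. We always have $|\tilde X_i|\le2^{k+1}$, and by symmetry $|\tilde X_i|\ge2^k$ with conditional probability at least $1/2$. Moreover, $2^k>t$ with probability between $1-e^{-T_i(t)}\ge T_i(t)/2$ and $T_i(t)$.

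For the parameters $p^X$ we also have $\PP(|X_i|>2t)\le T_i(t)\le\PP(|X_i|>t)$. So tail comparison applies, in both directions, to $\tilde X$ and to $X$ multiplied by independent random signs. Decouple $Q_o$, and then symmetrize and compare in each of the two copies. This gives
\[
\|Q_o\|_r\asymp\Big\|\sum_{i\ne j}a_{ij}\tilde X_i\tilde X_j'\Big\|_r=\|Z^TA^\sharp Z'\|_r\asymp\Gamma_r(A^\sharp,p^X)
\]
by Theorem~\ref{T1}. The same comparison with $p^V$, followed by Lemma~\ref{Llin}(b), gives $\|Q_d\|_r\asymp N_r((2^ka_{ii}),p^V)$. \qed

\section{Proof of Theorem~\ref{T3}}\label{S5}

By decoupling, \eqref{tails} and tail comparison, we may replace $X^TAX$ by $S=Z^TBZ'$, where $B=A^\sharp=(b_{uv})$. It then suffices to prove, for all $r\ge2$, that
\begin{align}
G_r(t)\le c_0t\quad&\Longrightarrow\quad\PP(|S|>t)\le e^{-r},\label{up}\\
G_r(t)>c_0t\quad&\Longrightarrow\quad\PP(|S|\ge ct)\ge e^{-Cr}.\label{low}
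\end{align}
The second implication is used with $r=\Lambda(t)+1$. Let $S'=Z^TB'Z'$, and put
\[
\beta_1=\sum_{u\in H}p_u,\qquad\beta_2=\sum_{u,v\notin H}p_up_v\one_{\{|b_{uv}|>t\}} .
\]
Then $\PP(S\ne S')\le2\beta_1+\beta_2$ and $\beta_2\le(\sR_r(B')/t)^r$. If $G_r(t)\le c_0t$, Theorem~\ref{T1} and Markov's inequality give $\PP(|S|>t)\le3c_0^r+(Cc_0)^r$. This proves \eqref{up} for small $c_0$, which we now fix.

For \eqref{low}, note that by Lemma~\ref{Llin}(a) any vector $v$ with entries in $[-t,t]$ satisfies
\begin{equation}\label{double}
N_{2r}(v)\le CN_r(v)+\sqrt{tN_r(v)} .
\end{equation}

If $u\in H$, then \eqref{double} gives $N_{2r}(\bar b_u)\le CN_r(\bar b_u)$. Lemma~\ref{Llin}(b) and the Paley-Zygmund inequality yield $\PP(|\ip{\bar b_u,Z'}|\ge ct)\ge e^{-Cr}$. By tail comparison, the same holds for the unclipped row. With probability at least $(1\wedge\beta_1)/2$, some $u\in H$ has $Z_u\ne0$. Conditioning on $(|Z_u|)_u$ and using the symmetry of the other terms of $S$, we get $\PP(|S|\ge ct)\ge e^{-Cr}(1\wedge\beta_1)$.

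Next let $n$ count the pairs $u,v\notin H$ with $|b_{uv}|>t$ and $Z_uZ_v'\ne0$. For $u\notin H$ we have $\sum_vp_v\one_{\{|b_{uv}|>t\}}\le1$. Hence $\E n=\beta_2$ and $\E n^2\le\beta_2(3+\beta_2)$, so $\PP(n\ge1)\ge(1\wedge\beta_2)/4$. Using symmetry in $Z'$ and then in $Z$ gives $\PP(|S|\ge t)\ge(1\wedge\beta_2)/16$.

Thus \eqref{low} holds unless $\beta_1+\beta_2\le e^{-\lambda r}$, where $\lambda$ is a large absolute constant with $e^{-\lambda}\le c_0/2$. In that case $\Gamma_r(B',p)\ge c_0t/2$, so $\|S'\|_r\ge ct$. Every row of $B'$ has $N_r\le t$, so \eqref{double} gives $\sR_{2r}(B')\le C\sqrt{t\sR_r(B')}\le C\|S'\|_r$. Apply Lemma~\ref{Lq} with exponent $2r$ to finite submatrices. Its second alternative bounds the $L_{2r}$ norm by a constant times the $L_r$ norm. Passing to the limit,
\[
\|S'\|_{2r}\le C\big(\|S'\|_r+\sR_{2r}(B')\big)\le C\|S'\|_r<\infty .
\]
The Paley-Zygmund inequality gives $\PP(|S'|\ge ct)\ge e^{-C_1r}$, with $C_1$ independent of $\lambda$. For $\lambda\ge C_1+1$ we have $\PP(S\ne S')\le\frac12e^{-C_1r}$, and \eqref{low} follows. \qed

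\appendix

\section{Proofs of Lemmas~\ref{Lent} and \ref{Llin}}

Let $\chi(z)=(1+z)\log(1+z)-z$, so that $\KL(\pi\|\nu)=\E_\nu\chi(d\pi/d\nu-1)$. We use the elementary bounds $\chi(z)\ge\frac12|z|\log(1+|z|)$ and $\chi(z)\le z^2$ for $z\ge-1$, and $\chi(z)\le z\log(1+z)$ for $z\ge0$.

\begin{proof}[Proof of Lemma~\ref{Lent}]
The first bound gives $\sum_a\phi(|\pi(a)-\nu(a)|,\nu(a))\le2\KL(\pi\|\nu)$. Keeping the points with $g(a)\ne0$ and using subadditivity proves (a). In (b), the point $1$ contributes at most $s\log(1+2s/b)\le2\phi(s,b)$. The other points contribute at most $s^2\le2\phi(s,b)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Llin}]
For (a), the part of $x$ on $\{i:|x_i|\le e^rp_i\}$ lies in $\lambda\cK_r$. On the other coordinates $\sum|x_i|\le\lambda$ and $|x_i|\le e^{\lambda r}p_i$. H\"older's inequality bounds $\sum|x_i|\|e_i\|$ over these coordinates by the second term.

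For the upper bound in (b), take $t_0$ from \eqref{HJ}. By symmetry, the event $\{\ip{v,Z}\ge t_0\}$ has probability at least $e^{-4r}$. By Lemma~\ref{Lent}(a), the conditional mean of $Z$ on this event lies in $\cK_{8r}$. Part (a) then gives $t_0\le CN_r(v)$.

For the lower bound, averaging over signs gives $\E|\ip{v,Z}|^r\ge\sum p_i|v_i|^r$. We may assume $v\ge0$ and consider $x\in\cK_r$ with $x\ge0$. Let $f_i\le3e^r$ be the density of $(1-x_i)P_{Z_i}+x_i\delta_1$ with respect to $P_{Z_i}$. Put $f=\prod f_i$ and $\varepsilon=1/(r-1)$. Comparing second derivatives shows that
\[
y^{1+\varepsilon}-1-(1+\varepsilon)(y-1)\le6e^2\varepsilon\,\chi(y-1)\qquad(0\le y\le3e^r).
\]
Lemma~\ref{Lent}(b) gives $\E f^{1+\varepsilon}\le\exp(24e^2\varepsilon r)\le C$. By H\"older's inequality, $\ip{v,x}=\E f\ip{v,Z}\le C\|\ip{v,Z}\|_r$.
\end{proof}

\section{Proof of Corollary~\ref{C2}}

The diagonal sum is handled by applying \eqref{zhou} to the diagonal of $A$, since $\max|a_{ij}|\le\tau_r(A)$. Removing the diagonal at most doubles $\tau_r(A)$, so assume that it is zero. Write $\tau=\tau_r(A)$ and $\mu=p^*$, with indices $u=(i,k)$ and $v=(j,l)$. By Corollary~\ref{C1} it suffices to bound each term of $\Gamma_r(A^\sharp,\mu)$ by $C(\sqrt{r\bar M}+r\tau)$.

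{\bf Step 1. Two estimates.} If $y,y'\in[0,1]^m$ have sums at most $4r$, then
\begin{equation}\label{tau}
\|D_{p+y}^{1/2}AD_{p+y'}^{1/2}\|_2\le C\tau .
\end{equation}
Indeed, the square of the left side is convex in $y$ and in $y'$. So we may take both to be indicators of sets of size at most $\lceil4r\rceil$. Splitting these sets into boundedly many pieces of size at most $r/2$ gives \eqref{tau}.

Next, let $\rho$ satisfy \eqref{rho} relative to $\mu$, and let $0\le s_v\le1$ with $\sum\phi(s_v,\mu_v)\le r$. Put $g_j=\sum_l\phi(s_{jl},\rho_{jl})$. We claim that there is a vector $y$ as in \eqref{tau} with
\begin{equation}\label{one}
\sum_l2^ls_{jl}\le C\sqrt{g_j(p_j+y_j)} .
\end{equation}
By \eqref{phi} and the Cauchy-Schwarz inequality, the left side is at most $\sqrt{g_jn_j}$, where $n_j=\sum_l4^l(s_{jl}+\rho_{jl})$.

It is also at most $C\sqrt{g_j}$. To see this, recall that $\rho_{jl}\le\sqrt{\mu_{jl}}\le e^{-4^l/2}$. The Cauchy-Schwarz argument handles the terms with $s_{jl}\le e^{-4^l/4}$. The other terms satisfy $\sum4^ls_{jl}\le4g_j$. Splitting them at $2^l=\sqrt{g_j}$ and using $s_{jl}\le1$ bounds their contribution by $6\sqrt{g_j}$.

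Finally, comparing each of $s_{jl}$ and $\rho_{jl}$ with $p_je^{-4^l/2}$ gives
\[
n_j\le Cp_j+2\sum_l\big(\phi(s_{jl},\mu_{jl})+\rho_{jl}\log(\rho_{jl}/\mu_{jl})\big).
\]
Let $y_j$ be the minimum of $1$ and the last term. Then $1\wedge n_j\le Cp_j+y_j$, which proves \eqref{one}. Combining it with \eqref{tau}, where $y'=e_i$, we get
\begin{equation}\label{row}
\sum_{j,l}|a_{ij}|2^ls_{jl}\le C\tau\Big(\sum_jg_j\Big)^{1/2}.
\end{equation}

{\bf Step 2. The bilinear and row terms.} Using \eqref{one} with $\rho=\mu$ on both sides, and then \eqref{tau}, gives $\sB_r\le Cr\tau$.

Let $b_i=(2^la_{ij})_{(j,l)}$ and $\sigma_i^2=\sum_ja_{ij}^2p_j$. The supremum of $\ip{b_i,x}$ over $\cK_r$ is at most $C\sqrt r\tau$ by \eqref{row}. It is also at most $C\sqrt{re^r}\sigma_i$, by \eqref{phi} and the bound $|x_v|\le e^r\mu_v$. Since $\sum_l2^{lr}e^{-4^l}\le(C\sqrt r)^r$, we obtain $N_r(b_i)^r\le(C\sqrt r)^r\tau^{r-2}\sigma_i^2$. Row $(i,k)$ of $A^\sharp$ is $2^kb_i$, so
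\[
\sR_r\le Cr\tau^{1-2/r}\bar M^{1/r}\le C(r\tau+\sqrt{r\bar M}).
\]

{\bf Step 3. The pair term.} Let $w$ be admissible, and let $T=\{u:\rho_u>p_ie^{-4^k/2}\}$. By \eqref{rho}, $\sum_{u\in T}4^k\rho_u\le2r$. By \eqref{row}, (W2) and the Cauchy-Schwarz inequality, the rows in $T$ contribute at most
\[
C\tau\sum_{u\in T}\rho_u2^k\sqrt{h_u}\le Cr\tau .
\]
The same holds for the columns in $T$, since $w$ is symmetric.

For the other entries we use the inequality $zw\le\phi(w,b)+bz^2e^z$ for $z\ge0$, which follows by comparing $z$ with $\log(1+w/b)$. Take $b=\rho_u\rho_v$ and $z=\eta|a_{ij}|2^{k+l}$ with $0<\eta\le1/(2\tau)$, so that $z\le(4^k+4^l)/4$. Summing and using (W2) gives
\[
\eta\sum_{u,v\notin T}|A^\sharp_{uv}|w_{uv}\le r+\eta^2\bar M\Big(\sum_k4^ke^{-4^k/4}\Big)^2 .
\]
The choice $\eta=(2\tau)^{-1}\wedge\sqrt{r/\bar M}$ yields $\sW_r\le C(r\tau+\sqrt{r\bar M})$. \qed

\end{document}
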